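\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bY}{\overline Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathfrak X}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\st}{\mathsf t}
\newcommand{\ts}{\widetilde s}
\newcommand{\eps}{\varepsilon}
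\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The trigonometric Casimir connection of a Kac--Moody algebra]
{The trigonometric Casimir connection of a symmetrisable Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a symmetrisable Kac--Moody algebra. We construct a flat trigonometric connection with values in a reduced form of the Yangian of $\g$. Its residues are the Casimir operators of a Lie algebra $\tg\supset\g$, which we produce inside the Yangian by a Birkhoff factorisation. On integrable modules, the connection is equivariant under the Weyl group. We prove that its monodromy over the Tits cone is given by the quantum Weyl group operators of the quantum affinization of $\g$. For affine $\g$, this describes the action of the double affine braid group on modules of any level in terms of the quantum toroidal algebra.
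\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$, positive roots $\Phi_+$ and Weyl group $W$. In \cite{TL}, Toledano Laredo attached to $\g$ the \emph{trigonometric Casimir connection}
\begin{equation}\label{eq:finite}
\nabla=d+du_i\,T(u^i)-\frac{\hbar}{2}\sum_{\alpha\in\Phi_+}\frac{d\alpha}{e^\alpha-1}\,\kappa_\alpha
\end{equation}
Here $\{u_i\},\{u^i\}$ are dual bases of $\h^*,\h$, and $\kappa_\alpha$ is the truncated Casimir operator of the root $\alpha$. The $T(h)$ are commuting elements of the Yangian $Y_\hbar(\g)$ which deform $h\otimes v\in\g[v]$.\footnote{Our $\hbar$ is twice that of \cite{TL}, and the loop generators are rescaled accordingly.} He proved that $\nabla$ is flat and $W$--equivariant. He conjectured that its monodromy is the quantum Weyl group action of the affine braid group on modules over the quantum loop algebra $U_q(L\g)$.

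\subsection{}
The rational Casimir connection makes sense for any symmetrisable Kac--Moody algebra, and Appel and Toledano Laredo computed its monodromy in that generality \cite{ATL}. The Yangian, the quantum loop algebra and the functor of Gautam and Toledano Laredo relating them \cite{GTL2} also exist in that generality. The connection \eqref{eq:finite} has resisted such an extension because of the imaginary roots.

The difficulty can be seen when the Cartan matrix is symmetric. Maulik and Okounkov \cite{MO} showed that the quantum connection of Nakajima varieties has the shape \eqref{eq:finite}. The sum, however, runs over the roots of a Lie algebra which is defined geometrically and is in general larger than $\g$. Their formula was extended to quivers with potential in \cite{COZZ}. These constructions apply to modules of geometric origin. On the algebraic side, Zhu \cite{Zh} recently defined difference equations for quantum loop groups of arbitrary shuffle type. He leaves open the existence of their differential limit and the description of its monodromy.

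As for the monodromy conjecture, it was proved in \cite{GTL4} for tensor products of evaluation modules of $\sltwo$, by a method which extends to $\mathfrak{sl}_n$. A reduction of the finite type case to $\sltwo$, and work in progress of Bezrukavnikov and Okounkov on geometric modules, are reported in \cite[\S1.1]{TLY}.

\subsection{}
Let now $\g$ be any symmetrisable Kac--Moody algebra. We adjoin to $Y_\hbar(\g)$ elements $T(h)$ for all $h\in\h$. Let $\bY$ be the quotient of the resulting algebra by the elements which act by zero on every irreducible module in category $\cO$. Write $t_\beta\in\h$ for the element dual to $\beta\in\h^*$.

\begin{theoremA}
The algebra $\bY$ contains a canonical Lie algebra $\tg=\h\oplus\bigoplus_{\beta>0}(\tg_\beta\oplus\tg_{-\beta})$ which contains $\g$, has finite--dimensional root spaces, and carries a non--degenerate invariant form. Set $C_\beta=\sum_af_ae^a$, where $\{f_a\},\{e^a\}$ are dual bases of $\tg_{-\beta},\tg_\beta$. Then
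$$\nabla^0=d+du_i\,T(u^i)-\hbar\sum_{\beta>0}\frac{d\beta}{e^\beta-1}\,C_\beta$$
is flat. On an integrable $\bY$--module in category $\cO$, the connection
$$\nabla=\nabla^0-\frac\hbar2\sum_{\beta\in\Phi_+^{\mathrm{re}}}\frac{d\beta}{e^\beta-1}\,t_\beta$$
is flat and $W$--equivariant over the interior of the complexified Tits cone.
\end{theoremA}

The Casimir tensors of $\tg$ are characterised by three simple identities (Theorem \ref{ss:tensors}). On each weight space of a module in category $\cO$, the sum defining $\nabla^0$ is finite.

\subsection{}
Over the Tits cone, $\nabla$ is singular only on the hyperplanes $\beta\in2\pi\ii\Z$ with $\beta$ real. The corresponding braid group is generated, up to signs, by the half--turns $\sigma_{i,k}$ about the hyperplanes $\alpha_i=2\pi\ii k$. It is the affine braid group if $\g$ is of finite type, and the double affine braid group if $\g$ is affine.

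\begin{theoremB}
Let $V$ be an integrable, non--resonant $\bY$--module in category $\cO$, and $q=e^{\pi\ii\hbar}$. Let $E_{i,k},F_{i,k}$ be the loop generators of $U_q(L\g)$, acting on $V$ by the Gamma function formulae \eqref{eq:EF}. In the basis of asymptotic solutions of $\nabla$, the monodromy of $\sigma_{i,k}$ is equal to the quantum Weyl group operator of the pair $(E_{i,k},F_{i,-k})$.
\end{theoremB}

Non--resonance is defined in \S\ref{ss:nonres}. It holds after any rescaling of $V$ outside a countable set, and it is not needed if the scaling parameter is formal. If $\g$ is finite--dimensional, Theorem A reduces to the theorem of \cite{TL} and Theorem B to the statement conjectured there. Our concern is the infinite--dimensional case, where the connection itself has to be found.

The tori of the imaginary roots lie outside the open Tits cone, and we do not compute the monodromy of $\nabla^0$ around them. Nor do we compare $\tg$ with the Lie algebra of \cite{MO}.

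\subsection{}
The paper is organised as follows. Section \ref{se:yangian} fixes conventions on Yangians.

In Section \ref{se:tensors} we construct $\tg$. We look for a triangular gauge transformation $R(s)$ which makes the Drinfeld tensor product polynomial in the spectral parameter $s$. The Casimir tensors are read off from its residue at infinity. In finite and affine type, such a twist is known \cite{EKP,GTLW,AGW}, and is obtained from a standard coproduct which is already available (see \cite{GNW} for the affine case). We proceed in the opposite direction, and obtain $R(s)$ from a Birkhoff factorisation on Verma modules. The idea of finding a Lie algebra in the first coefficient of an $R$--matrix is that of \cite{MO}.

Section \ref{se:connection} proves flatness and equivariance. Section \ref{se:monodromy} reduces Theorem B to rank one, in the way introduced by Cherednik for the affine KZ connection \cite{Ch}.

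This reduction needs an equality of operators for $\sltwo$, which is stronger than the equivalence of representations proved in \cite{GTL4}. We establish it in Section \ref{se:rank one}. The test modules used there are the equivariant cohomologies of cotangent bundles of Grassmannians, whose monodromy was studied through integral formulae in \cite{TV}.

\section{The Yangian of a Kac--Moody algebra}\label{se:yangian}

\subsection{Notation}
Let $(a_{ij})_{i,j\in\mathbf I}$ be a generalised Cartan matrix, symmetrised by coprime positive integers $d_i$. Let $\g\supset\h$ be the corresponding Kac--Moody algebra \cite{Ka}. The simple roots $\alpha_i\in\h^*$ are linearly independent, $(\alpha_i,\alpha_j)=d_ia_{ij}$, and $t_i=t_{\alpha_i}=d_i\alpha_i^\vee$. We write $\beta\leq\gamma$ if $\gamma-\beta$ is a sum of simple roots, and $\beta<\gamma$ if moreover $\beta\ne\gamma$. Fix $\hbar\in\C^\times$.

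\subsection{Generators and relations}
The Yangian $Y_\hbar(\g)$ is generated by $\h$ and elements $x^\pm_{i,r},\xi_{i,r}$, where $i\in\mathbf I$ and $r\geq0$ \cite[\S2]{GTL2}. The $\xi_{i,r}$ commute with each other and with $\h$, $\xi_{i,0}=t_i$, and $x_{i,r}^\pm$ has weight $\pm\alpha_i$. With $a=\hbar(\alpha_i,\alpha_j)/2$, the remaining relations are
\begin{align}
[\xi_{i,r+1},x^\pm_{j,s}]-[\xi_{i,r},x^\pm_{j,s+1}]&=\pm a(\xi_{i,r}x^\pm_{j,s}+x^\pm_{j,s}\xi_{i,r})\label{eq:xi x}\\
[x^\pm_{i,r+1},x^\pm_{j,s}]-[x^\pm_{i,r},x^\pm_{j,s+1}]&=\pm a(x^\pm_{i,r}x^\pm_{j,s}+x^\pm_{j,s}x^\pm_{i,r})\label{eq:x x}\\
[x^+_{i,r},x^-_{j,s}]&=\delta_{ij}\xi_{i,r+s}\label{eq:x+x-}
\end{align}
and the Serre relations. Set $x_i^\pm=x^\pm_{i,0}$ and $\xi_i(u)=1+\hbar\sum_r\xi_{i,r}u^{-r-1}$. For a polynomial $f=\sum f_rv^r$, set $x_i^\pm[f]=\sum f_rx^\pm_{i,r}$. Relation \eqref{eq:xi x} says that conjugation by $\xi_i(u)$ acts on $x_j^\pm[f]$ by multiplying $f$ by $g_{ij}(u-v)^{\pm1}$, where $g_{ij}(u)=(u+a)/(u-a)$.

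Let $Y$ be the algebra obtained by omitting the Serre relations and adjoining, as in \cite{AGW}, elements $T(h)$ which are linear in $h\in\h$. These commute with each other, with $\h$ and with the $\xi_{i,r}$, and satisfy
$$T(t_i)=\xi_{i,1}-\tfrac\hbar2t_i^2,\qquad[T(h),x^\pm_{j,r}]=\pm\alpha_j(h)\,x^\pm_{j,r+1}$$
There is a triangular decomposition $Y\cong Y^-\otimes Y^0\otimes Y^+$. Here $Y^\pm$ is generated by the $x^\pm_{i,r}$, and $Y^0$ is the polynomial algebra on $\h$, $T(\h)$ and the $\xi_{i,r}$ with $r\geq2$. Indeed, if \eqref{eq:x x} is dropped as well, the relations are straightening rules, and $Y^\pm$ are free. The relators \eqref{eq:x x} of one sign span a space normalised by $Y^0$. They commute with the generators of the other sign, by \eqref{eq:xi x} and \eqref{eq:x+x-}.

The algebra $Y$ has an anti--involution $\top$ which fixes $Y^0$ and exchanges $x^+_{i,r}$ and $x^-_{i,r}$. It also has automorphisms $\tau_s$ which fix $\h$ and are given by
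$$x_i^\pm[f(v)]\mapsto x_i^\pm[f(v+s)],\qquad\xi_i(u)\mapsto\xi_i(u-s),\qquad T(h)\mapsto T(h)+sh$$

\subsection{Simple modules}\label{ss:simple}
A module is in category $\cO$ if it is a sum of finite--dimensional weight spaces, and its weights lie below a finite set. For a character $\chi$ of $Y^0$, let $M=Y^-\one$ be the Verma module of $Y$ with highest weight $\chi$, and $\pr:M\to L$ its irreducible quotient. The kernel of $\pr$ consists of the vectors $m$ such that $Y^+m$ has no component along $\one$. It does not depend on the values of $\chi$ on the new generators. Every irreducible $Y_\hbar(\g)$--module in category $\cO$ therefore extends to a $Y$--module.

We call these extensions \emph{simple modules}, and let $\bY$ be the quotient of $Y$ by the intersection of their annihilators. A simple module has a non--degenerate contravariant form for $\top$. Every dominant integral weight is the highest weight of a simple module \cite[\S3]{GTL2}. An identity in $\bY$ or $\bY\otimes\bY$ may be checked on simple modules or on their tensor products.

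\subsection{The Drinfeld coproduct}
There is an algebra homomorphism $\Delta_s:Y\to(Y\otimes Y)((s^{-1}))$ for which $\h$ is primitive and
\begin{equation}\label{eq:Drinfeld}
\begin{aligned}
\Delta_s(\xi_i(u))&=\xi_i(u-s)\otimes\xi_i(u)\\
\Delta_s(T(h))&=(T(h)+sh)\otimes1+1\otimes T(h)\\
\Delta_s(x_i^+[f])&=x_i^+[f(v+s)]\otimes1+\sum_{k\geq0}\frac{\xi_i^{(k)}(-s)}{k!}\otimes x_i^+[v^kf]\\
\Delta_s(x_i^-[f])&=\sum_{k\geq0}x_i^-[v^kf(v+s)]\otimes\frac{\xi_i^{(k)}(s)}{k!}+1\otimes x_i^-[f]
\end{aligned}
\end{equation}
where $\xi_i^{(k)}$ is the $k$th derivative of $\xi_i$; see \cite[\S4]{GTL3} and \cite[\S3]{GTLW}. The verification does not depend on the Cartan matrix. The mixed terms in \eqref{eq:x x} and \eqref{eq:x+x-} cancel because $g_{ij}(u)g_{ji}(-u)=1$. The remaining terms in \eqref{eq:x+x-} combine by the residue theorem applied to $\xi_i(u-s)\otimes\xi_i(u)$. Note that $(\tau_t\otimes1)\Delta_s=\Delta_{s+t}$.

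\section{The Casimir tensors}\label{se:tensors}

\subsection{}\label{ss:tensors}
Consider a family of tensors $\Omega_\beta$ of weight $(-\beta,\beta)$, indexed by $\beta>0$. Set $\Omega=\sum\Omega_\beta$ and $\Omega(h)=\sum\beta(h)\Omega_\beta$, and put $\Omega_\beta=0$ unless $\beta>0$. Identities between such sums are read weight by weight. We impose the following conditions.
\begin{itemize}
\item[($\Omega1$)] $\Omega_{\alpha_i}=x_i^-\otimes x_i^+$, and $\Omega_{m\alpha_i}=0$ for $m\geq2$.
\item[($\Omega2$)] $[\Omega,x_i^-\otimes1+1\otimes x_i^-]=x_i^-\otimes t_i$ and $[\Omega,x_i^+\otimes1+1\otimes x_i^+]=-t_i\otimes x_i^+$.
\item[($\Omega3$)] The operators $T(h)\otimes1+1\otimes T(h)-\hbar\,\Omega(h)$, $h\in\h$, commute.
\end{itemize}

\begin{theorem}\hfill
\begin{enumerate}
\item There is a unique family $\Omega_\beta\in\bY^-_{-\beta}\otimes\bY^+_\beta$ satisfying $(\Omega1)$--$(\Omega3)$.
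\item Let $\tg_{-\beta}$ and $\tg_\beta$ be the spans of the left and right tensor factors of $\Omega_\beta$, paired so that $\Omega_\beta$ is the canonical tensor. If $f\in\tg_{-\beta}$ and $e\in\tg_\beta$, then $[e,f]=(e,f)t_\beta$, and for any $\gamma\not\leq\beta$
\begin{align}
[\Omega_\gamma,1\otimes f]+[\Omega_{\gamma-\beta},f\otimes1]&=0\label{eq:inv f}\\
[\Omega_\gamma,e\otimes1]+[\Omega_{\gamma-\beta},1\otimes e]&=0\label{eq:inv e}
\end{align}
\item The sum $\tg$ of $\h$ and the $\tg_{\pm\beta}$ is a Lie algebra containing $\g$. The above pairings and the form on $\h$ make up an invariant form on $\tg$.
\end{enumerate}
\end{theorem}

\noindent The proof is given in \S\ref{ss:Birkhoff}--\S\ref{ss:end tensors}.

\subsection{A Birkhoff factorisation}\label{ss:Birkhoff}
Let $M$ be a Verma module. An element of $\Hom(M,Y^-_{-\beta}\otimes M)$ acts on $V\otimes M$ for any $Y$--module $V$. We say that it is \emph{of type $\beta$} if it raises weights in $M$ by $\beta$.

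\begin{proposition}
There is a series $R(s)=1+\sum_{\beta>0}R_\beta(s)$, where $R_\beta$ is a power series in $s^{-1}$ without constant term and with coefficients of type $\beta$, such that the operators
$$D_s(y)=R(s)\Delta_s(y)R(s)^{-1},\qquad y\in Y$$
preserve $(V\otimes M)[s]$ for any $Y$--module $V$. Moreover, $(\tau_t\otimes1)R(s)=R(s+t)$.
\end{proposition}
\begin{proof}
Define a $\C[s]$--linear map $G:(V\otimes M)[s]\to(V\otimes M)((s^{-1}))$ by
$$G(w\otimes F\one)=\Delta_s(F)(w\otimes\one),\qquad w\in V,\ F\in Y^-$$
By \eqref{eq:Drinfeld}, $\Delta_s(Y^0Y^+)$ preserves $V[s]\otimes\one$. The triangular decomposition then shows that the image of $G$ is stable under $\Delta_s(Y)$.

Again by \eqref{eq:Drinfeld}, $G=1+\sum_{\beta>0}G_\beta$, where the coefficients of $G_\beta$ are of type $\beta$. The equation $RG=P$ has a unique solution with $R$ as in the statement and $P=1+\sum P_\beta$ preserving polynomials. Indeed, assume that $R_\gamma$ is known for $\gamma<\beta$, and apply $G_\beta+\sum_{0<\gamma<\beta}R_\gamma G_{\beta-\gamma}$ to a vector. The polynomial part of the result gives $P_\beta$, and the rest gives $-R_\beta$.

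The weights of $M$ are bounded above, so $P$ is invertible on $(V\otimes M)[s]$. Hence the image of $G$ is $R^{-1}(V\otimes M)[s]$, which proves the first claim. The second follows from uniqueness, since $(\tau_t\otimes1)G(s)=G(s+t)$.
\end{proof}

\subsection{}\label{ss:first order}
Define $\Omega^M=\sum\Omega^M_\beta$ by $R(s)=1-\hbar\,\Omega^Ms^{-1}+O(s^{-2})$. It is invariant under $\tau_t\otimes1$.

\begin{lemma}
The family $\Omega^M_\beta$ satisfies $(\Omega1)$--$(\Omega3)$ on $V\otimes M$, and
\begin{equation}\label{eq:D}
\begin{aligned}
D_s(x_i^\pm)&=x_i^\pm\otimes1+1\otimes x_i^\pm\\
D_s(T(h))&=(T(h)+sh)\otimes1+1\otimes T(h)-\hbar\,\Omega^M(h)
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Since $D_s(y)$ is polynomial, it is the polynomial part of $R\Delta_s(y)R^{-1}$. This gives \eqref{eq:D}, and hence $(\Omega3)$. The coefficients of $s^{-1}$ in $\Delta_s(x_i^-)$ and $\Delta_s(x_i^+)$ are $\hbar x_i^-\otimes t_i$ and $-\hbar t_i\otimes x_i^+$. Thus $(\Omega2)$ is the coefficient of $s^{-1}$ in $R\Delta_s(x_i^\pm)=D_s(x_i^\pm)R$.

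The coefficient of $s^{-1}$ in $\Delta_s(x^-_{i,r})$ is $\hbar x_i^-\otimes\xi_{i,r}=\hbar x_i^-\otimes[x_i^+,x^-_{i,r}]$. The coefficient of $s^{-1}$ in $G_{\alpha_i}$ is therefore $\hbar x_i^-\otimes x_i^+$, so that $\Omega^M_{\alpha_i}=x_i^-\otimes x_i^+$.

Let $m\geq2$ and take $V=Y$. By $(\Omega2)$ and induction on $m$, the left factors of $\Omega^M_{m\alpha_i}$ commute with $x_i^+$. They have negative weight and lie in the image of the Yangian of $\sltwo$ at the node $i$. That algebra is a locally finite $\sltwo$--module under the adjoint action, so they vanish.
\end{proof}

\subsection{Descent to simple modules}\label{ss:descent}

\begin{lemma}
Let $L$ and $L'=M/N$ be simple modules. Then the coefficients of $R(s)$ preserve $L\otimes N$, and therefore act on $L\otimes L'$.
\end{lemma}
\begin{proof}
Assume that this holds for $R_\gamma$, $\gamma<\beta$. Let $y=\tau_{-s}(x^+_{i,r})\in Y[s]$. Then $\Delta_s(y)$ is the sum of $x^+_{i,r}\otimes1$ and a term of weight $(0,\alpha_i)$. The component of weight $(\alpha_i-\beta,\beta)$ of $D_s(y)$ is thus equal to $[R_\beta,x^+_{i,r}\otimes1]$, modulo operators which preserve $L\otimes N$.

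The map $L\otimes N\to L\otimes L'$ induced by this commutator is both polynomial and $O(s^{-1})$, so it is zero. The map induced by $R_\beta$ therefore commutes with $Y^+\otimes1$.

Now an endomorphism $\theta$ of $L$ which has weight $-\beta$ and commutes with $Y^+$ is zero. Otherwise, take a weight vector $w$ of maximal weight with $\theta w\neq0$. Then $\theta w$ would be a singular vector below the highest weight.
\end{proof}

We write $\Omega_\beta$ for the operator induced by $\Omega^M_\beta$ on $L\otimes L'$. For each $t\in\C$, the operators $D_t(y)$ make $L\otimes L'$ into a $Y$--module.

\subsection{Rigidity}\label{ss:rigidity}
Let $h\in\Ker\beta$, and choose $h'$ with $\beta(h')=1$. The component of weight $(-\beta,\beta)$ of the commutator in $(\Omega3)$ reads
\begin{equation}\label{eq:T Omega}
[T(h)\otimes1+1\otimes T(h),\Omega_\beta]=\hbar\sum_{\beta'+\beta''=\beta}\beta'(h)\,\Omega_{\beta'}\Omega_{\beta''}
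\end{equation}

\begin{lemma}
Assume that $\beta>0$ is not a multiple of a simple root. Let $V$ be a vector space with operators $A(h)$, $h\in\Ker\beta$. Let $X:V\otimes M\to V\otimes L$ raise the weight of the second factor by $\beta$, where $L$ is the irreducible quotient of $M$. If $X$ intertwines the operators $1\otimes x_i^-$ and $A(h)\otimes1+1\otimes T(h)$, then $X=0$.
\end{lemma}
\begin{proof}
For each $i$, there is an $h\in\Ker\beta$ with $\alpha_i(h)\neq0$. Taking iterated commutators shows that $X$ intertwines $1\otimes x^-_{i,r}$ for all $r$. Since $X$ kills $V\otimes\one$, it is zero.
\end{proof}

By induction on $\beta$, the lemma shows that $(\Omega1)$--$(\Omega3)$ have only one solution on $L\otimes L'$. These conditions are preserved by the map which flips the two factors and transposes each of them with respect to the contravariant form. Consequently,
\begin{equation}\label{eq:symmetry}
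\text{$\Omega_\beta$ on $L\otimes L'$ is the flipped transpose of $\Omega_\beta$ on $L'\otimes L$.}
\end{equation}

Let $\psi$ be a matrix coefficient of a simple module. By construction, there is a $\tau_t$--invariant element $f_\psi\in Y^-_{-\beta}$ which acts as $(1\otimes\psi)\Omega_\beta$ on every simple module. We call it a \emph{left leg} of $\Omega_\beta$. By \eqref{eq:symmetry}, $(\psi\otimes1)\Omega_\beta$ is similarly the action of an element $e_\psi\in Y^+_\beta$, which is the image under $\top$ of a left leg. We call it a \emph{right leg}.

\subsection{The legs are primitive}\label{ss:primitive}

\begin{proposition}
Let $f$ be a left leg and $e$ a right leg of $\Omega_\beta$. On the tensor product of any two simple modules, $D_s(f)=f\otimes1+1\otimes f$, the identities \eqref{eq:inv f}--\eqref{eq:inv e} hold, and
\begin{equation}\label{eq:ef}
[\Omega_\beta,1\otimes f]=f\otimes t_\beta
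\end{equation}
\end{proposition}
\begin{proof}
We argue by induction on $\beta$. We shall use that $\Delta_s(f)$ only has components of weight $(-\gamma,\gamma-\beta)$ with $0\leq\gamma\leq\beta$, by \eqref{eq:Drinfeld}.

\emph{Step 1. The first claim implies the others.} If it holds, then
$$\Delta_s(f)=f\otimes1+1\otimes f+\hbar s^{-1}[\Omega,f\otimes1+1\otimes f]+O(s^{-2})$$
The components with $\gamma\not\leq\beta$ give \eqref{eq:inv f}, and \eqref{eq:inv e} follows by \eqref{eq:symmetry}.

The component of weight $(-\beta,0)$ of $\Delta_s(f)$ is the image of $\tau_s(f)=f$ under the homomorphism
$$x_i^-[g]\mapsto\sum_kx_i^-[v^kg]\otimes\xi_i^{(k)}(s)/k!$$
It is therefore equal to $f\otimes(1+\hbar t_\beta s^{-1})+O(s^{-2})$. This gives \eqref{eq:ef}.

\emph{Step 2. The components with $\gamma\leq\beta$.} If $\beta$ is a multiple of a simple root, the first claim follows from $(\Omega1)$ and \eqref{eq:D}. Assume that it is not. Let $L_1,L_2,L_3$ be simple, and $\pr:M\to L_3$ the Verma cover. Let $V=L_1\otimes L_2$, with $Y$ acting by $D_t$ for some $t\in\C$. Set
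$$\widehat\Omega_\eta=\Omega_\eta^{13}+\Omega_\eta^{23},\qquad X=\pr\circ\,\Omega^M_\beta-\widehat\Omega_\beta\circ\pr:V\otimes M\to V\otimes L_3$$
The matrix coefficients of $X$ in the last factor are the operators $D_t(f)-f\otimes1-1\otimes f$. By induction, $\pr\circ\,\Omega^M_\eta=\widehat\Omega_\eta\circ\pr$ for $\eta<\beta$.

Both $\Omega^M$ and $\widehat\Omega$ satisfy $(\Omega2)$, because $x_i^-$ acts primitively on $V$. Hence $X$ intertwines the action of $x_i^-$ on the last factor.

Let $h\in\Ker\beta$. By \eqref{eq:D}, $T(h)$ acts on $V$ as $A(h)-\hbar\,\Omega^{12}(h)$, where $A(h)=(T(h)+th)\otimes1+1\otimes T(h)$. Apply \eqref{eq:T Omega} to $V\otimes M$, to $L_1\otimes L_3$ and to $L_2\otimes L_3$, and subtract. Writing $T^3(h)$ for the action on the last factor, we get
\begin{multline}\label{eq:X}
[A(h)-\hbar\,\Omega^{12}(h)+T^3(h),X]\\
=\hbar\Bigl(\sum_{\beta'+\beta''=\beta}\beta'(h)[\Omega^{13}_{\beta'},\Omega^{23}_{\beta''}]+[\Omega^{12}(h),\widehat\Omega_\beta]\Bigr)\circ\pr
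\end{multline}
Write $X=\sum_{\gamma\geq0}X_\gamma$, where $X_\gamma$ lowers the weight of $L_1$ by $\gamma$. For $\gamma\leq\beta$, the corresponding component of the right--hand side of \eqref{eq:X} is
$$\hbar\,\gamma(h)\bigl([\Omega^{13}_\gamma,\Omega^{23}_{\beta-\gamma}]+[\Omega^{12}_\gamma,\Omega^{23}_\beta]\bigr)\circ\pr$$
This vanishes if $\gamma=0$ or $\gamma=\beta$, since then $\gamma(h)=0$. If $0<\gamma<\beta$, it vanishes by \eqref{eq:inv e} for the right legs of $\Omega_\gamma$, which holds by induction.

Let $\gamma\leq\beta$, and assume that $X_{\gamma'}=0$ for all $\gamma'<\gamma$. Then \eqref{eq:X} shows that $X_\gamma$ intertwines $A(h)+T^3(h)$. By Lemma \ref{ss:rigidity}, $X_\gamma=0$. Thus $X_\gamma=0$ for all $\gamma\leq\beta$.

\emph{Step 3. The remaining components.} Since $t$ was arbitrary, $D_s(f)$ and $f\otimes1+1\otimes f$ agree in all components with $\gamma\leq\beta$. The component $\gamma$ of $\Delta_s(f)=R^{-1}D_s(f)R$ only involves the components $\gamma'\leq\gamma$ of $D_s(f)$, and $\Delta_s(f)$ has no component with $\gamma\not\leq\beta$. Therefore
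$$\Delta_s(f)=f\otimes1+1\otimes f+O(s^{-1})$$
Conjugating by $R$ and taking the polynomial part proves the first claim.
\end{proof}

\subsection{End of the proof of Theorem \ref{ss:tensors}}\label{ss:end tensors}
Let $\tg_{-\beta},\tg_\beta\subset\bY$ be the spans of the left and right legs of $\Omega_\beta$. The formula
$$(e_{\psi'},f_\psi)=(\psi'\otimes\psi)\Omega_\beta=\psi'(f_\psi)=\psi(e_{\psi'})$$
defines a pairing between them. It is non--degenerate because matrix coefficients separate the elements of $\bY$. Applying $\psi'\otimes1$ to \eqref{eq:ef} gives $[e,f]=(e,f)t_\beta$.

Choose a simple module $L$ whose highest weight $\lambda$ satisfies $(\lambda,\beta)\neq0$. If $f\in\tg_{-\beta}$ kills the highest weight vector, then $(e,f)=0$ for all $e$, so $f=0$. Hence $\tg_{-\beta}$ embeds in a weight space of $L$, and is finite--dimensional. The canonical tensor of the pairing acts as $\Omega_\beta$ on every $L\otimes L'$. This proves (1) and (2).

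By \eqref{eq:inv f}--\eqref{eq:inv e}, the bracket of two root spaces whose weights do not add up to zero lies in the root space of the sum. So $\tg$ is a Lie algebra. Take $\gamma>\beta$, and pair \eqref{eq:inv e} with $e'\in\tg_{\gamma-\beta}$ and $f\in\tg_{-\gamma}$. This gives $([f,e],e')=(f,[e,e'])$. The identity \eqref{eq:inv f} gives the same with the signs of the roots reversed. Together with $[e,f]=(e,f)t_\beta$, this is the invariance of the form. Finally, $\tg$ contains $\h$ and the $x_i^\pm$, which generate a copy of $\g$. \qed

\begin{remark}
If $\g$ is finite--dimensional, its own Casimir tensors satisfy $(\Omega1)$--$(\Omega3)$, since the operators in $(\Omega3)$ are then the coproducts of the $T(h)$. By uniqueness, $\tg=\g$.
\end{remark}

\section{The trigonometric Casimir connection}\label{se:connection}

\subsection{Flatness}
Write $\Omega_\beta=f_\beta\otimes e_\beta$, with a sum over dual bases understood. Set $C_\beta=f_\beta e_\beta$ and $\varphi_\beta=(e^\beta-1)^{-1}$. The covariant derivatives of $\nabla^0$ are $\partial_h+Q(h)$, where
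$$Q(h)=T(h)-\hbar\sum_{\beta>0}\beta(h)\varphi_\beta C_\beta$$
This is a formal power series in the variables $z_i=e^{-\alpha_i}$ with coefficients in $\bY$. On a weight space of a module in category $\cO$, it is a rational function.

\begin{theorem}
The connection $\nabla^0$ is flat.
\end{theorem}
\begin{proof}
The forms $\varphi_\beta\,d\beta$ are closed, so we must show that $[Q(h),Q(h')]=0$. Set $\langle\beta,\eta\rangle=\beta(h)\eta(h')-\beta(h')\eta(h)$. Multiplying the two tensor factors in $(\Omega3)$ gives
$$\gamma(h')[T(h),C_\gamma]-\gamma(h)[T(h'),C_\gamma]=\hbar\sum_{\beta+\eta=\gamma}\langle\beta,\eta\rangle f_\beta f_\eta e_\beta e_\eta$$
Therefore $[Q(h),Q(h')]=\hbar^2(\Sigma_1+\Sigma_2)$, where
\begin{align*}
\Sigma_1&=\sum_{\beta,\eta}\langle\beta,\eta\rangle(\varphi_\beta\varphi_\eta-\varphi_{\beta+\eta})\,f_\beta f_\eta e_\beta e_\eta\\
\Sigma_2&=\sum_{\beta,\gamma}\langle\beta,\gamma\rangle\,\varphi_\beta\varphi_\gamma\,f_\beta[e_\beta,f_\gamma]e_\gamma
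\end{align*}
Since $\varphi_\beta\varphi_\eta=\varphi_{\beta+\eta}(1+\varphi_\beta+\varphi_\eta)$ and $\langle\cdot,\cdot\rangle$ is skew,
$$\Sigma_1=\sum_{\beta,\eta}\langle\beta,\eta\rangle\,\varphi_\beta\varphi_{\beta+\eta}\,(f_\beta f_\eta e_\beta e_\eta-f_\eta f_\beta e_\eta e_\beta)$$
In $\Sigma_2$, the terms with $\beta=\gamma$ vanish, and so do those with $\beta,\gamma$ incomparable, by \eqref{eq:inv e}. The others come in pairs indexed by $(\beta,\beta+\eta)$ and $(\beta+\eta,\beta)$. By \eqref{eq:inv e} and \eqref{eq:inv f},
\begin{align*}
f_\beta[e_\beta,f_{\beta+\eta}]e_{\beta+\eta}&=-f_\beta f_\eta[e_\beta,e_\eta]\\
f_{\beta+\eta}[e_{\beta+\eta},f_\beta]e_\beta&=[f_\beta,f_\eta]e_\eta e_\beta
\end{align*}
Hence
$$\Sigma_2=-\sum_{\beta,\eta}\langle\beta,\eta\rangle\,\varphi_\beta\varphi_{\beta+\eta}\bigl(f_\beta f_\eta[e_\beta,e_\eta]+[f_\beta,f_\eta]e_\eta e_\beta\bigr)=-\Sigma_1\qedhere$$
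\end{proof}

\subsection{Equivariance}\label{ss:equivariance}
Let $V$ be a $\bY$--module in category $\cO$ which is integrable over $\g$. The triple exponentials $\ts_i=\exp(e_i)\exp(-f_i)\exp(e_i)$, where $e_i=x_i^+/\sqrt{d_i}$ and $f_i=x_i^-/\sqrt{d_i}$, define an action of the Tits extension $\widetilde W$ of $W$ on $V$ \cite[\S8]{TL}. Set $\kappa_i=x_i^+x_i^-+x_i^-x_i^+$.

\begin{lemma}
The following hold on $V$, for $h\in\h$ and $\beta\notin\Z\alpha_i$:
$$\ts_iC_\beta\ts_i^{-1}=C_{s_i\beta},\qquad\ts_iT(h)\ts_i^{-1}=T(s_ih)-\tfrac\hbar2\alpha_i(h)\kappa_i$$
\end{lemma}
\begin{proof}
By $(\Omega2)$, the operator $\sum_k\Omega_{\beta+k\alpha_i}$ on $V\otimes V$ commutes with the diagonal action of $x_i^\pm$, and hence with $\ts_i\otimes\ts_i$. Separating weights shows that $\ts_i\otimes\ts_i$ conjugates $\Omega_\beta$ to $\Omega_{s_i\beta}$. This gives the first identity.

If $\alpha_i(h)=0$, then $T(h)$ commutes with $x_i^\pm$. For $h=t_i$, the second identity is the one for $\sltwo$ proved in \cite[\S3.5]{TL}.
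\end{proof}

Let $\mathcal T^\circ$ be the interior of the Tits cone, and set
$$\X=\{\omega\in\h\mid\Re\omega\in\mathcal T^\circ,\ \beta(\omega)\notin2\pi\ii\Z\text{ for all real roots }\beta\}$$

\begin{theorem}
The connection $\nabla=\nabla^0-\frac\hbar2\sum_{\beta\in\Phi^{\mathrm{re}}_+}t_\beta\varphi_\beta\,d\beta$ on $\X\times V$ is holomorphic, flat and $\widetilde W$--equivariant.
\end{theorem}
\begin{proof}
On a compact subset of $\mathcal T^\circ$, all but finitely many positive roots are bounded below by a fixed positive multiple of their height \cite[Prop.~3.12]{Ka}. The added sum therefore converges. It is closed and takes values in $\h$, so $\nabla$ is flat.

Assume that $C_\beta\neq0$ on $V$ and that $\beta$ is not a real root. By the lemma and $(\Omega1)$, $w\beta>0$ for all $w\in W$. Hence $\Re\beta>0$ on $\X$, and $\varphi_\beta$ has no pole there.

The reflection $s_i$ permutes the terms of $\nabla$ with $\beta\neq\alpha_i$. The term $\beta=\alpha_i$ is $-\frac\hbar2\kappa_i\varphi_{\alpha_i}d\alpha_i$. Since $\varphi_{-\alpha_i}=-1-\varphi_{\alpha_i}$, it changes by $-\frac\hbar2\kappa_i\,d\alpha_i$. By the lemma, $du_j\,T(u^j)$ changes by the opposite amount.
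\end{proof}

This completes the proof of Theorem A.

\section{The monodromy theorem}\label{se:monodromy}

\subsection{Non--resonant modules}\label{ss:nonres}
Let $V$ be as in \S\ref{ss:equivariance}. On each weight space, the series $\xi_i(v)$ and $\mathsf x_i^\pm(v)=\sum_rx^\pm_{i,r}v^{-r-1}$ are expansions of rational functions \cite[\S3]{GTL2}. Choose $\varpi_i\in\h$ with $\alpha_j(\varpi_i)=\delta_{ij}$, and set $\st_i=T(\alpha_i^\vee)/2$.

\begin{definition}
$V$ is \emph{non--resonant} if $\hbar\notin\Q$ and the following hold for each $i$.
\begin{enumerate}
\item On any $\alpha_i$--string of weight spaces, no two poles of the functions $\xi_i(v)$, $\mathsf x_i^\pm(v)$ differ by a non--zero integer.
\item On any weight space, no two eigenvalues of $T(\varpi_i)$, and no two eigenvalues of $\st_i$, differ by a non--zero integer.
\end{enumerate}
\end{definition}

Multiplying $x^\pm_{i,r},\xi_{i,r}$ by $\eps^r$ and $T(h)$ by $\eps$ turns $V$ into a module $V_\eps$ for the parameter $\eps\hbar$. This multiplies the connection form by $\eps$. The module $V_\eps$ is non--resonant for all but countably many $\eps$.

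\subsection{The action of the quantum loop algebra}
Let $V$ be non--resonant. Set $q_i=e^{\pi\ii d_i\hbar}$, $K_i=q_i^{\alpha_i^\vee}$ and
$$g_i^\pm(v)=\lim_{n\to\infty}n^{\mp\hbar t_i}\prod_{m=1}^n\xi_i(v\pm m)$$
Define
\begin{equation}\label{eq:EF}
\begin{aligned}
E_{i,k}&=q_i^{1/2}\,\frac{\Gamma(1-d_i\hbar)}{\sqrt{d_i}}\sum\operatorname{Res}\ e^{2\pi\ii kv}g_i^-(v)\,\mathsf x_i^+(v)\,dv\\
F_{i,k}&=q_i^{-1/2}\,\frac{\Gamma(1-d_i\hbar)}{\sqrt{d_i}}\sum\operatorname{Res}\ e^{2\pi\ii kv}g_i^+(v)\,\mathsf x_i^-(v)\,dv
\end{aligned}
\end{equation}
where the residues are taken at the poles of $\mathsf x_i^+$ and $\mathsf x_i^-$ respectively. These operators define an integrable action of the quantum affinization $U_q(L\g)$ on $V$, by the main theorem of \cite[\S5]{GTL2}. To obtain \eqref{eq:EF} from the formulae of that paper, apply them to $V_{-1}$. Then compose with the isomorphism $U_q(L\g)\cong U_{q^{-1}}(L\g)$ which reverses the loop grading, and rescale by $q_i^{\pm1/2}$.

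The operators $E=E_{i,k}$, $F=F_{i,-k}$ and $K=K_i$ generate an action of $U_{q_i}(\sltwo)$. Its quantum Weyl group operator acts on a vector of weight $\lambda$ by
$$S_{i,k}=\sum_{a-b+c=-\lambda(\alpha_i^\vee)}(-1)^bq_i^{b-ac}E^{(a)}F^{(b)}E^{(c)}$$
This is Lusztig's operator $T''_{i,1}$ \cite[Ch.~5]{Lu}, which is the one used in \cite[\S4]{TL}.

\subsection{The braid group}
The group $\widetilde W\ltimes2\pi\ii Q^\vee$ acts on $\X\times V$ and preserves $\nabla$, with the lattice acting trivially on $V$. Let $\B$ be the orbifold fundamental group of the quotient of $\X$ by this group. It is an extension of van der Lek's extended Artin group \cite{vdL} by the group of signs generated by the $\ts_i^2$.

The tube $\mathcal C=\{\Re\alpha_j>0\text{ for all }j\}\subset\X$ is convex, and serves as base point. Let $s_{i,k}$ be the reflection in the hyperplane $\alpha_i=2\pi\ii k$. Take $\omega\in\mathcal C$ close to a generic point of this hyperplane, and join it to $s_{i,k}\omega$ by a counterclockwise half--turn. This path and $\ts_i$ define an element $\sigma_{i,k}\in\B$, which acts on flat sections over $\mathcal C$ by
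$$(\sigma_{i,k}f)(\omega)=\ts_i\,f(s_{i,k}\omega)$$
The $\sigma_{i,k}$ and the signs generate $\B$. Indeed, a generic path crosses the real walls one at a time, and translation by $2\pi\ii\alpha_i^\vee$ is the product of two consecutive $\sigma_{i,k}$, up to a sign.

\subsection{}\label{ss:main}
In the coordinates $z_i=e^{-\alpha_i}$, the connection $\nabla$ has logarithmic singularities on the unit polydisc, along the coordinate hyperplanes. By condition (2) of \S\ref{ss:nonres}, it has on each weight space a unique fundamental solution
$$\Psi(\omega)=H(z)\,e^{-T(\omega)}$$
with $H$ holomorphic on the polydisc and $H(0)=1$. We use $\Psi$ to identify $V$ with the space of flat sections over $\mathcal C$. The following is Theorem B.

\begin{theorem}
If $V$ is non--resonant, then $\sigma_{i,k}$ acts on $V$ as $S_{i,k}$, for all $i\in\mathbf I$ and $k\in\Z$.
\end{theorem}
\begin{proof}
Write $\omega=\omega'+\alpha\,\alpha_i^\vee/2$, where $\alpha=\alpha_i(\omega)$ and $\omega'\in\Ker\alpha_i$. The reflection $s_{i,k}$ fixes $\omega'$ and replaces $\alpha$ by $4\pi\ii k-\alpha$. Moreover, $T(\omega')$ commutes with the $x^\pm_{i,r}$. Thus $\sigma_{i,k}$ acts as $e^{T(\omega')}\mu\,e^{-T(\omega')}$, where
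$$\mu=e^{\alpha\st_i}H(\omega)^{-1}\,\ts_i\,H(s_{i,k}\omega)\,e^{(\alpha-4\pi\ii k)\st_i}$$

Fix $\alpha$ near $2\pi\ii k$. The function $H$ is continued along the half--turn by a differential equation in $z_i$, whose coefficients are holomorphic in the other $z_j$ near $0$. Hence $\mu$ is a convergent power series $\sum\mu_nz^n$ in the variables $z_j$, $j\neq i$.

The action of $\sigma_{i,k}$ does not depend on $\omega'$. This gives $[T(\varpi_j),\mu_n]=n_j\mu_n$ for $j\neq i$. Now $\mu_n\ts_i^{-1}$ preserves weight spaces, and $\ts_i$ commutes with $T(\varpi_j)$. Non--resonance therefore forces $\mu_n=0$ for $n\neq0$, and $\sigma_{i,k}$ acts as $\mu_0$.

Let $H_i$ be the restriction of $H$ to $\{z_j=0,\ j\neq i\}$. On this face, only the term $\beta=\alpha_i$ of $\nabla$ survives, by $(\Omega1)$. It follows that $H_i$ commutes with $T(\Ker\alpha_i)$, and that $\Psi_i(\alpha)=H_i(e^{-\alpha})e^{-\alpha\st_i}$ solves
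\begin{equation}\label{eq:rank one}
\frac{df}{d\alpha}=\Bigl(\frac\hbar2\,\frac{\kappa_i}{e^\alpha-1}-\st_i\Bigr)f
\end{equation}
Since $\Psi_i(\alpha+2\pi\ii k)=\Psi_i(\alpha)e^{-2\pi\ii k\st_i}$, we obtain
$$\mu_0=e^{2\pi\ii k\st_i}\,\Theta_i\,e^{-2\pi\ii k\st_i},\qquad\Theta_i=\Psi_i(\alpha)^{-1}\,\ts_i\,\Psi_i(e^{\pi\ii}\alpha)$$
where $\alpha>0$ is small.

The elements $x^\pm_{i,r}/\sqrt{d_i}$ and $\xi_{i,r}/d_i$ define an action of $Y_{d_i\hbar}(\sltwo)$ on each $\alpha_i$--string of $V$. These strings are finite--dimensional. Theorem \ref{ss:rank one} below gives $\Theta_i=S_{i,0}$. Finally, conjugation by $e^{2\pi\ii k\st_i}$ maps $E_{i,0}$ to $E_{i,k}$ and $F_{i,0}$ to $F_{i,-k}$.
\end{proof}

\begin{remark}
Without any non--resonance assumption, $\Psi$ and the operators \eqref{eq:EF} for $V_\eps$ are holomorphic near $\eps=0$ on each weight space. The theorem therefore holds over $\C[[\eps]]$ for every integrable $\bY$--module in category $\cO$. This is the formal setting in which the conjecture of \cite{TL} was stated.
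\end{remark}

\section{The case of $\sltwo$}\label{se:rank one}

\subsection{}\label{ss:rank one}
In this section $\g=\sltwo$, and we drop the index $i$. Set $E=E_0$, $F=F_0$, $S=S_0$ and $h=\alpha^\vee$.

\begin{theorem}
On any finite--dimensional, non--resonant $Y_\hbar(\sltwo)$--module $V$, we have $\Theta=S$.
\end{theorem}

We deduce this from the following statement, which is proved in \S\ref{ss:test}--\S\ref{ss:end rank one}.

\begin{proposition}
If $V$ is finite--dimensional and $\eps$ is small, then on $V_\eps$
\begin{equation}\label{eq:conj}
\Theta E=-FK\Theta,\qquad\Theta F=-K^{-1}E\Theta
\end{equation}
\end{proposition}

\begin{proof}[Proof of the theorem]
Let $\eps$ be small and generic. The operator $S$ also satisfies \eqref{eq:conj} \cite[Ch.~5]{Lu}. Hence $c=S^{-1}\Theta$ commutes with $U_q(\sltwo)$ and with $S$, so $\Theta^2=c^2S^2$. Let $c_m$ be the action of $c$ on the multiplicity space of the irreducible module of highest weight $m$.

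On each weight space, $\Theta^2=\Psi(\alpha)^{-1}\,\ts^{\,2}\,\Psi(e^{2\pi\ii}\alpha)$ is conjugate to $(-1)^hq^\kappa$. This is because the residue $\eps\hbar\kappa/2$ of \eqref{eq:rank one} is small and semisimple.

On the weight $m-2j$ of the irreducible $U_q(\sltwo)$--module of highest weight $m$, the operator $S^2$ is the scalar $(-1)^mq^{2j(m-j)+m}$ \cite[Prop.~5.2.2]{Lu}. The exponent is the corresponding eigenvalue of $\kappa$. Thus $\Theta^2$ and $S^2$ are diagonalisable on each weight space, with the same eigenvalues.

Comparing them on the weight space of weight $m$ gives $c_m^2=1$, by descending induction on $m$. Both $\Theta$ and $S$ tend to $\ts$ as $\eps\to0$, so $c=1$. Finally, $\Theta$ and $S$ are meromorphic functions of $\eps\in\C$, and are regular at $\eps=1$.
\end{proof}

\subsection{Test modules}\label{ss:test}
Let $a_1,\dots,a_N$ be distinct numbers, and set $a_{bc}=a_b-a_c$. Let $V(a)$ have a basis $v_I$ indexed by the subsets $I\subset\{1,\dots,N\}$. Write $J$ for the complement of $I$, and set
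\begin{align*}
\xi(u)v_I&=\prod_{c\in I}\Bigl(1+\frac\hbar{u-a_c}\Bigr)\prod_{c\in J}\Bigl(1-\frac\hbar{u-a_c}\Bigr)v_I\\
x_r^+v_I&=\sum_{b\in J}a_b^r\prod_{c\in I}\Bigl(1+\frac\hbar{a_{bc}}\Bigr)v_{I\cup b}\\
x_r^-v_I&=\sum_{b\in I}a_b^r\prod_{c\in J}\Bigl(1-\frac\hbar{a_{bc}}\Bigr)v_{I\setminus b}
\end{align*}
This is the Drinfeld tensor product of $N$ two--dimensional evaluation modules. On it, $\st\,v_I=\frac12(\sum_Ia_c-\sum_Ja_c-N\hbar/2)v_I$.

It suffices to prove \eqref{eq:conj} on the modules $V(a)$, for $a$ and $\hbar$ real, small and generic. To see this, regard $Y_\hbar(\sltwo)$ as a graded algebra over $\C[\hbar]$. The Taylor coefficients in $\eps$ of $\Theta\ts^{-1},E,F,K$ on $V_\eps$ are the actions of homogeneous elements which do not depend on $V$.

Suppose that a non--zero homogeneous element vanishes on all the test modules. Divide it by a maximal power of $\hbar$, and set $\hbar=0$. We obtain a non--zero element of $U(\sltwo[v])$ which vanishes on all tensor products of two--dimensional evaluation modules. This is impossible (cf.\ \cite[App.~A]{GTL1}).

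\subsection{The affine KZ connection}
Let $\F$ be the space of functions on the orbit of $a\in\C^N$ under the symmetric group $\mathfrak S_N$. Let $x_j$ be multiplication by the $j$th coordinate, and $P_j$ the exchange of the coordinates $j$ and $j+1$. The operators $x_j$ and
$$s_j=P_j-\hbar\,(x_j-x_{j+1})^{-1}(1-P_j)$$
define an action of the degenerate affine Hecke algebra on $\F$. Write $s_{ij}$ for the resulting action of the transpositions. The connection
$$d+\sum_jx_j\,dy_j-\hbar\sum_{i<j}\Bigl(\frac{s_{ij}-1}{e^{y_i-y_j}-1}-\frac12\Bigr)d(y_i-y_j)$$
is flat and $\mathfrak S_N$--equivariant (\cite{Ch}, and \cite[\S7]{TL}).

Let $\mu$ be a composition of $N$, and $\F^\mu\subset\F$ the invariants of the corresponding Young subgroup. This is the space of functions on ordered set partitions of type $\mu$. Consider the stratum where the coordinates within each block are equal.

The sums of the covariant derivatives over the blocks are regular on this stratum. They commute with each other and with the Young subgroup. They therefore define a flat connection $\nabla^\mu$ with fibre $\F^\mu$, in variables $y_1,y_2,\dots$ indexed by the blocks.

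Let $\mathcal S^\mu$ be its space of flat sections over the chamber $y_1>y_2>\cdots$. We identify $\mathcal S^\mu$ with $\F^\mu$ by taking leading terms as all the differences $y_c-y_{c+1}$ tend to $+\infty$.

Let $w_0\in\mathfrak S_N$ be the longest element, and let a bar denote the reversal of a sequence. Define
$$\Theta':\mathcal S^\mu\to\mathcal S^{\bar\mu},\qquad(\Theta'f)(y)=w_0\,f(\bar y)$$
Here $f$ is continued to the opposite chamber by rotating small values of $y$ by $e^{\ii\phi}$, $0\leq\phi\leq\pi$.

\subsection{Two blocks}\label{ss:two}
Let $\iota_L:\F^{k+1,l}\to\F^{k,1,l}$ and $\iota_R:\F^{k,l+1}\to\F^{k,1,l}$ be the inclusions. In the opposite directions we have the symmetrisers $\pi_L=1+\sum_{j\leq k}s_{j,k+1}$ and $\pi_R=1+\sum_{j>k+1}s_{k+1,j}$. The Hall--Littlewood symmetrisation formula gives
\begin{align*}
(\pi_Lf)(I,J)&=\sum_{b\in I}\prod_{c\in I\setminus b}\Bigl(1+\frac\hbar{a_{bc}}\Bigr)f(I\setminus b,b,J)\\
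(\pi_Rf)(I,J)&=\sum_{b\in J}\prod_{c\in J\setminus b}\Bigl(1-\frac\hbar{a_{bc}}\Bigr)f(I,b,J\setminus b)
\end{align*}
Identify $v_I$ with the delta function at $(I,J)$. Then $V(a)=\bigoplus_{k+l=N}\F^{k,l}$, with $x^+=\pi_L\iota_R$ and $x^-=\pi_R\iota_L$.

This is the natural action of $\sltwo$ on $(\F\otimes(\C^2)^{\otimes N})^{\mathfrak S_N}$. It follows that on $\F^{k,l}$
$$\ts=(-1)^kw_0,\qquad\frac\kappa2=\sum_{i\leq k<j}(s_{ij}-1)+kl+\frac N2$$
Hence the solutions of \eqref{eq:rank one} are the flat sections of $\nabla^{k,l}$ at $y=(\alpha/2,-\alpha/2)$, multiplied by $(e^{\alpha/2}-e^{-\alpha/2})^{\hbar(kl+N/2)}$. Therefore
\begin{equation}\label{eq:Theta}
\Theta=(-1)^kq^{kl+N/2}\,\Theta'\qquad\text{on }\F^{k,l}
\end{equation}

\subsection{Three blocks}\label{ss:three}
The exponents of $\nabla^{k,1,l}$ along the wall $y_1=y_2$ are the eigenvalues of $\hbar(\iota_L\pi_L-k-1)$. These are $0$ on the image of $\iota_L$, and $-(k+1)\hbar$ on $\Ker\pi_L$.

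Near the wall, a flat section is thus uniquely a sum of flat sections $f_0+(y_1-y_2)^{-(k+1)\hbar}f_1$ with $f_0,f_1$ holomorphic. On the wall, $f_0$ takes values in $\F^{k+1,l}$ and $f_1$ in $\Ker\pi_L$. The restriction of $f_0$ is an arbitrary flat section of $\nabla^{k+1,l}$, and it determines $f_0$. We obtain two maps:
\begin{itemize}
\item $\hat\iota_L:\mathcal S^{k+1,l}\to\mathcal S^{k,1,l}$, which extends a section holomorphically off the wall;
\item $\hat\pi_L:\mathcal S^{k,1,l}\to\mathcal S^{k+1,l}$, which sends $f$ to the limit of $\pi_Lf$ on the wall.
\end{itemize}
The wall $y_2=y_3$ gives maps $\hat\iota_R,\hat\pi_R$ in the same way. Set $\hat e=\hat\pi_L\hat\iota_R$ and $\hat f=\hat\pi_R\hat\iota_L$.

Rotating the chamber preserves the above decompositions, and reversal exchanges the two walls. Consequently,
\begin{equation}\label{eq:rotation}
\Theta'\hat e=\hat f\,\Theta',\qquad\Theta'\hat f=\hat e\,\Theta'
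\end{equation}

\subsection{}\label{ss:Gamma}
We now compute $\hat e$ and $\hat f$. For a subset $A\subset\{1,\dots,N\}$ with $n$ elements and $b\in A$, set
$$w_b=\prod_{c\in A\setminus b}\Bigl(1+\frac\hbar{a_{bc}}\Bigr),\qquad G^A_b(a,\hbar)=\Gamma(1-n\hbar)\prod_{c\in A}\frac{\Gamma(1-a_{bc})}{\Gamma(1-a_{bc}-\hbar)}$$
For a function $f$ on $A$, set $\pi f=\sum_bw_bf(b)$. Let $\iota$ be the constant function $1$, and $\mathsf a$ the operator of multiplication by $b\mapsto a_b$. Consider the equation
\begin{equation}\label{eq:hyper}
\frac{df}{dy}=\Bigl(\hbar\,\frac{\iota\pi-n}{e^y-1}+\mathsf a\Bigr)f
\end{equation}
Let $f_b$ be its solution of the form $e^{a_by}(\delta_b+O(e^{-y}))$.

\begin{lemma}\hfill
\begin{enumerate}
\item $\lim_{y\to0}\pi f_b(y)=w_b\,G^A_b(a,\hbar)$.
\item The solution of \eqref{eq:hyper} which is holomorphic at $y=0$, with value $\iota$, is $\sum_bG_b^A(-a,-\hbar)f_b$.
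\end{enumerate}
\end{lemma}
\begin{proof}
(1) Set $z=e^{-y}$, and write $(1-z)^{n\hbar}f_b=\sum_{m\geq0}g_mz^{m-a_b}$. Put $U_m=\sum_{j<m}\pi g_j$, so that $U_1=w_b$. The equation becomes $(a_b-m-\mathsf a)g_m=\hbar U_m\iota$. Since
$$1+\hbar\sum_{c\in A}\frac{w_c}{u-a_c}=\prod_{c\in A}\Bigl(1+\frac\hbar{u-a_c}\Bigr)$$
it follows that
$$U_{m+1}=U_m\prod_{c\in A}\frac{m-a_{bc}-\hbar}{m-a_{bc}}$$
Hence $U_m\sim w_bG^A_b(a,\hbar)\,m^{-n\hbar}/\Gamma(1-n\hbar)$. As $z\to1$, we get
$$\sum_m\pi g_m\,z^m=(1-z)\sum_mU_{m+1}z^m\sim w_b\,G^A_b(a,\hbar)\,(1-z)^{n\hbar}$$

(2) The operators $\iota\pi$ and $\mathsf a$ are symmetric for the form $\sum_bw_bf(b)g(b)$, and the $w_b$ are invariant under $(a,\hbar)\mapsto(-a,-\hbar)$. So the pairing of a solution of \eqref{eq:hyper} with a solution $f_b^-$ of the equation for $(-a,-\hbar)$ is constant.

Letting $y\to\infty$ shows that $f_c$ and $f_b^-$ pair to $\delta_{bc}w_b$. Letting $y\to0$ shows that the holomorphic solution and $f_b^-$ pair to $\lim\pi f_b^-$. Now apply (1).
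\end{proof}

\subsection{Proof of Proposition \ref{ss:rank one}}\label{ss:end rank one}
Let $y_2-y_3\to\infty$ in $\nabla^{k,1,l}$, keeping $y=y_1-y_2$ finite. The leading terms of flat sections then satisfy a direct sum of equations \eqref{eq:hyper}, one for each set $A=I\cup b$. This holds up to adding a scalar to $\mathsf a$, which does not affect Lemma \ref{ss:Gamma}.

The equation in $y$ depends holomorphically on $e^{y_3-y_2}$ near $0$, and its residue at $y=0$ is constant. Taking leading terms therefore commutes with $\hat\iota_L$ and $\hat\pi_L$, and these maps are computed by the lemma. The same holds for $\hat\iota_R$ and $\hat\pi_R$, with $A=J\cup b$ and $a$ replaced by $-a$.

Let $(I,b,J)$ be a partition of type $(k,1,l)$. We find that the coefficient of $v_{I\cup b}$ in $\hat e\,v_I$ is
$$\prod_{c\in I}\Bigl(1+\frac\hbar{a_{bc}}\Bigr)\,G_b^{I\cup b}(a,\hbar)\,G_b^{J\cup b}(a,-\hbar)$$
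and that the coefficient of $v_I$ in $\hat f\,v_{I\cup b}$ is
$$\prod_{c\in J}\Bigl(1-\frac\hbar{a_{bc}}\Bigr)\,G_b^{I\cup b}(-a,-\hbar)\,G_b^{J\cup b}(-a,\hbar)$$
On the other hand, for any subset $I'$ with complement $J'$, the function $g^\mp(v)$ acts on $v_{I'}$ by
$$\prod_{c\in I'}\frac{\Gamma(1\mp(v-a_c))}{\Gamma(1\mp(v-a_c+\hbar))}\ \prod_{c\in J'}\frac{\Gamma(1\mp(v-a_c))}{\Gamma(1\mp(v-a_c-\hbar))}$$
Comparing with \eqref{eq:EF}, we obtain
$$\hat e=\gamma_{k,l}\,q^{-1/2}E\ \text{ on }\F^{k,l+1},\qquad\hat f=\gamma_{l,k}\,q^{1/2}F\ \text{ on }\F^{k+1,l}$$
where
$$\gamma_{k,l}=\frac{\Gamma(1-(k+1)\hbar)\,\Gamma(1+(l+1)\hbar)}{\Gamma(1-\hbar)\,\Gamma(1+\hbar)}$$

Since $\Theta'$ exchanges the two blocks, these constants cancel in \eqref{eq:rotation}. Thus $\Theta'E=qF\Theta'$ and $\Theta'F=q^{-1}E\Theta'$. By \eqref{eq:Theta},
\begin{align*}
\Theta E&=-q^{l+1-k}F\Theta=-FK\Theta&&\text{on }\F^{k,l+1}\\
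\Theta F&=-q^{k-l-1}E\Theta=-K^{-1}E\Theta&&\text{on }\F^{k+1,l}
\end{align*}
This proves \eqref{eq:conj}, and completes the proof of Theorem B. \qed

\end{document}
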